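\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\res}{\restriction}

\begin{document}

\title[Hyperfiniteness and stretched exponential growth]{Hyperfiniteness of Borel Graphs of Stretched Exponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Borel graph of growth $\exp(O(r^\gamma))$ with $\gamma<1$ is hyperfinite, as is every increasing union of such graphs with a common $\gamma$. In particular, all Borel actions of the first Grigorchuk group are hyperfinite, which answers Weiss's question for a group of intermediate growth. We also prove that all Borel actions, free or not, of finitely generated metabelian groups and of finitely generated amenable linear groups are hyperfinite. This includes $\Z\wr\Z$. Both results come from one general theorem, which implies that every bounded degree Borel graph of polynomial Borel dimension growth with polynomial control is hyperfinite. The proof is a finite injury construction of marker regions whose boundaries are chosen by a multiplicative weights rule.
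\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

Descriptive combinatorics asks which constructions on graphs and group actions can be carried out in a Borel way. Surveys of the subject, and of its connection with countable Borel equivalence relations, can be found in \cite{KM} and \cite{Kec}. For actions of amenable groups the central problem is hyperfiniteness, and that is the problem we study here.

An equivalence relation on a standard Borel space $X$ is {\em hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. We call a Borel graph $G$ on $X$ hyperfinite if its connectedness relation is, and a Borel action of a countable group hyperfinite if its orbit equivalence relation is. We write $B_G(x,r)$ for the closed ball of radius $r$ about $x$ in $G$. If a group $\Gamma$ with a finite symmetric generating set $\Sigma$ acts on $X$, the {\em Schreier graph} of the action joins distinct points $x$ and $\sigma\cdot x$ for $\sigma\in\Sigma$. Its components are the orbits, and its balls are no larger than those of the Cayley graph of $\Gamma$.

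Weiss \cite{Wei} asked whether every Borel action of a countable amenable group is hyperfinite. By the theorem of Ornstein and Weiss \cite{OW} this is true after a null set is discarded. The answer is positive for finitely generated groups of polynomial growth \cite{JKL}, for abelian groups \cite{GJ}, for locally nilpotent groups \cite{SS}, and for polycyclic groups \cite{CJMST23}. The abelian case introduced the orthogonal marker method. Gao, Jackson, Krohne and Seward \cite{GJKS} later developed this method into a source of toast structures, colorings and matchings for actions of $\Z^n$.

A companion question for graphs asks whether subexponential growth implies hyperfiniteness (see \cite{CJMST20}). Bernshteyn and Yu \cite{BY} proved this for polynomial growth. Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} reached growth $\exp(O(r^\gamma))$ for $\gamma\approx 0.1523$, and they report an improvement by Yu to $\gamma=3-2\sqrt2\approx0.1716$. No group of intermediate growth is known in this range, and Grigorchuk's gap conjecture predicts that there is none with $\gamma<1/2$. Our first result covers every exponent below $1$.

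\begin{thm}\label{thm:growth}
Let $0<\gamma<1$ and let $G_1\subseteq G_2\subseteq\cdots$ be Borel graphs on a standard Borel space $X$. Suppose that for every $n$ and every $x\in X$ there is a constant $A$ such that $|B_{G_n}(x,r)|\leq 2^{Ar^\gamma}$ for all $r\geq1$. Then $\bigcup_nG_n$ is hyperfinite.
\end{thm}

The statement fails for $\gamma=1$, as a free probability measure preserving action of the free group of rank $2$ shows. The first Grigorchuk group has intermediate growth \cite{Gri}, and its growth is $\exp(O(r^{0.768}))$ \cite{Bar}. We therefore obtain the following.

\begin{cor}\label{cor:grig}
Let $0<\gamma<1$ and let $\Gamma$ be a countable group whose finitely generated subgroups all have growth $\exp(O(r^\gamma))$. Then every Borel action of $\Gamma$ is hyperfinite. In particular, every Borel action of the first Grigorchuk group is hyperfinite.
\end{cor}

As far as we know, Weiss's question had not been answered for any group of intermediate growth.

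Among groups of exponential growth, two known difficulties are infinite asymptotic dimension and non-free actions. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST23} proved that free Borel actions of the lamplighter group $\Z_2\wr\Z$ are hyperfinite, and left its non-free actions open. The group $\Z\wr\Z$, which has infinite asymptotic dimension, is singled out in \cite{GMRS} as the next test case for Weiss's question. Our second result covers all actions of both groups.

\begin{thm}\label{thm:groups}
Let $\Gamma$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $\Gamma/N$ is virtually nilpotent. Then every Borel action of $\Gamma$ is hyperfinite. In particular, this holds for all finitely generated metabelian groups and all finitely generated amenable linear groups over a field.
\end{thm}

Both theorems come from one general result. We state it here for a single graph. The version for increasing unions is Theorem~\ref{thm:main}.

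\begin{thm}\label{thm:dim}
Let $G$ be a Borel graph of bounded degree on $X$. Suppose there is a constant $a$ such that, for all sufficiently large $s$, there is a Borel partition of $X$ into sets of diameter at most $s^a$, at most $s^a$ of which meet any given ball of radius $s$. Then $G$ is hyperfinite.
\end{thm}

The closest earlier result is \cite[Theorem C]{GMRS}. It gives hyperfiniteness when $X$ can be covered by $O(s^\beta)$ Borel families of $s$-separated sets of diameter $O(s^\alpha)$, provided that $\alpha\beta\leq1/4$. That theorem needs no bound on the size of balls, and its authors show that their method cannot go beyond $1/4$. They conjecture that subexponential Borel dimension growth suffices \cite[Conjecture F(2)]{GMRS}, and they point to the polynomial case as a goal. Theorem~\ref{thm:dim} settles the polynomial case for graphs of bounded degree, with no restriction on $\alpha$ and $\beta$. We do not settle the question for arbitrary subexponential growth, nor Weiss's question in general.

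Our method shares one feature with orthogonal markers. The construction proceeds in stages, and each stage starts at a new scale and works down through the smaller ones. In the orthogonal marker method the new boundaries are moved so as to avoid the old ones, and this requires more room at each scale than there are boundaries to avoid. We let new regions overwrite old ones, and we allow a ball to be split a fixed number $p$ of times. Only when it is split more often do we ask the next smaller scale for a repair. At scale $r$ this happens to a fraction of about $r^{-p}$ of the incoming requests, so a constant $p$ overcomes any polynomial bound. As a result each point is injured only finitely often at each scale. In the limit we obtain a hyperfinite subrelation of index at most $p+1$.

Several ingredients are borrowed. The final finite index argument goes back to Weiss and to Jackson, Kechris and Louveau \cite{JKL}. A set enlarged by a geometrically distributed radius is much more likely to swallow a given ball than to split it. This observation underlies the random decompositions of Linial and Saks \cite{LS} and Bartal \cite{Bartal}, and its consequence for the number of clusters meeting a ball appears in \cite{MPVX}. We replace the random radius by the multiplicative weights rule of Littlestone and Warmuth \cite{LW}, in the form where an expert may sit out a round \cite{FSSW}.

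In Section~\ref{sec:markers} we state the main technical theorem and review two known constructions, with proofs. Section~\ref{sec:single} analyzes repeated carving at one scale. In Section~\ref{sec:injury} we link the scales and prove the main technical theorem, and with it Theorem~\ref{thm:dim}. Theorem~\ref{thm:growth} and Corollary~\ref{cor:grig} are deduced in Section~\ref{sec:growth}, and Theorem~\ref{thm:groups} in Section~\ref{sec:groups}.

\section{Marker Partitions}\label{sec:markers}

Throughout, $X$ is a standard Borel space. By a {\em metric} on $X$ we mean a Borel function $\rho\colon X^2\to[0,\infty]$ which satisfies the metric axioms and whose balls $B(x,r)=\{y:\rho(x,y)\leq r\}$, for $r<\infty$, are finite. The main example is the path metric of a locally finite Borel graph. We put $B(C,r)=\bigcup_{x\in C}B(x,r)$, and we let $E_\rho$ be the equivalence relation of being at finite distance.

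A {\em marker partition} is a partition of $X$ into finite sets whose associated equivalence relation is Borel. Its members form a standard Borel space, and there is a Borel map selecting one point from each member. The {\em mesh} of the partition is the supremum of the diameters of its members. Its {\em $s$-multiplicity} is the supremum, over $x\in X$, of the number of members meeting $B(x,s)$.

\begin{defn}\label{def:poly}
Let $a\geq1$ be an integer. A metric has {\em polynomial markers of exponent $a$} if the following hold for all sufficiently large $s$.
\begin{enumerate}
\item[(P1)] $|B(x,s)|\leq 2^{s^a}$ for all $x\in X$.
\item[(P2)] There is a marker partition whose mesh and $s$-multiplicity are both at most $s^a$.
\end{enumerate}
\end{defn}

The following is our main technical theorem.

\begin{thm}\label{thm:main}
Let $\rho_1\geq\rho_2\geq\cdots$ be metrics on $X$, all having polynomial markers of the same exponent $a$. Then $\bigcup_nE_{\rho_n}$ is hyperfinite.
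\end{thm}

The path metric of a graph of bounded degree satisfies (P1) for every $a\geq2$, so Theorem~\ref{thm:dim} is a special case.

We use two standard facts.

\begin{fact}[{\cite[Proposition 4.6]{KST}}]\label{fact:color}
A Borel graph of bounded degree has a Borel proper coloring with finitely many colors.
\end{fact}

\begin{fact}[{\cite[Proposition 1.3]{JKL}}]\label{fact:index}
Let $F\subseteq E$ be countable Borel equivalence relations. If $F$ is hyperfinite and each $E$-class contains only finitely many $F$-classes, then $E$ is hyperfinite.
\end{fact}

Every object constructed below is defined from earlier Borel objects by quantifying over integers and over the points of a ball. Such objects are Borel by the Lusin--Novikov theorem.

\subsection{Review of the ball carving construction}

The next lemma is the ball carving construction of Awerbuch and Peleg \cite{AP} and Linial and Saks \cite{LS}. Its Borel form is essentially \cite[Theorem D]{GMRS}. We include a proof because Section~\ref{sec:groups} needs the dependence on all the constants.

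\begin{lem}\label{lem:carve}
Let $s>0$, let $u,v\geq1$ be integers, and put $D=2s(u+1)$. Suppose that
\[
|B(x,D)|\leq2^u\quad\text{and}\quad|B(x,2D(v+1))|\leq 2^v
\]
for all $x\in X$. Then there is a marker partition of mesh at most $2D$ and $s$-multiplicity at most $v+1$.
\end{lem}

\begin{proof}
By Fact~\ref{fact:color}, fix a Borel coloring of $X$ with finitely many colors such that distinct points of the same color are more than $2D$ apart.

We first describe one round of the construction, applied to a Borel set $Y$. Go through the colors in order, and let $Y'$ be the part of $Y$ not yet removed. For each $z\in Y'$ of the current color, let $k\in\{0,\dots,u\}$ be least such that the sets
\[
C=Y'\cap B(z,2sk),\qquad C^+=Y'\cap B(z,2s(k+1))
\]
satisfy $|C^+|\leq2|C|$. Such a $k$ exists, since otherwise $|B(z,D)|>2^{u+1}$. The sets $C^+$ for the current color are pairwise disjoint. Remove them all and pass to the next color.

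At the end of the round the sets $C^+$ partition $Y$, and each has diameter at most $2D$. Two different sets $C$ are more than $2s$ apart, because a set produced together with $C$ or after it lies in $Y'\setminus C^+$. Let $Y^*$ be $Y$ minus the union of the sets $C$. It contains at most half of each $C^+$, so for all $x$ and $r$,
\[
|Y^*\cap B(x,r)|\leq\tfrac12|Y\cap B(x,r+2D)|.
\]

Now put $Y_0=X$ and $Y_{j+1}=Y_j^*$. For every $x$ we get
\[
|Y_{v+1}\cap B(x,0)|\leq2^{-v-1}|B(x,2D(v+1))|<1.
\]
Thus $Y_{v+1}$ is empty, and the sets $C$ from the $v+1$ rounds partition $X$. A ball of radius $s$ meets at most one set from each round.
\end{proof}

\begin{cor}\label{cor:carve}
For every $\gamma\in(0,1)$ there is an integer $q$ with the following property. Suppose that $A\geq1$ and that $|B(x,r)|\leq2^{Ar^\gamma}$ for all $x\in X$ and $r\geq1$. Then for every $s\geq1$ there is a marker partition whose mesh and $s$-multiplicity are at most $(2As)^q$.
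\end{cor}

\begin{proof}
Put $\kappa=1/(1-\gamma)$ and
\[
u=\lceil(4As)^\kappa\rceil,\qquad D=2s(u+1),\qquad v=\lceil(4AD)^\kappa\rceil.
\]
Then $AD^\gamma\leq4Asu^\gamma\leq u$ and $A(2D(v+1))^\gamma\leq4ADv^\gamma\leq v$, so Lemma~\ref{lem:carve} applies. Since $2As\geq2$, both $2D$ and $v+1$ are bounded by a power of $2As$ that depends only on $\gamma$.
\end{proof}

\subsection{Review of the finite index argument}

The following criterion is the argument used for groups of polynomial growth in \cite{JKL}. What matters for us is that the multiplicity bound is needed only at infinitely many scales, and that these scales may depend on the point. For a sequence of metrics $\rho_m$ we write $B_m(x,r)$ for the balls of $\rho_m$.

\begin{lem}\label{lem:criterion}
Let $\rho_1\geq\rho_2\geq\cdots$ be metrics on $X$, and let $\sR_m$ be a marker partition of $\rho_m$-mesh at most $D_m$. Let $r_m\to\infty$ satisfy $D_1+\cdots+D_{m-1}\leq r_m/2$. Suppose there is an integer $p$ such that, for every $x$, there are infinitely many $m$ for which $B_m(x,r_m)$ meets at most $p+1$ members of $\sR_m$. Then $E=\bigcup_mE_{\rho_m}$ is hyperfinite.
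\end{lem}

\begin{proof}
Let $\pi_m\colon X\to X$ be a Borel map sending each member of $\sR_m$ to one of its points. Put $\varphi_m=\pi_m\circ\cdots\circ\pi_1$. Since the metrics decrease,
\[
\rho_{m+1}(x,\varphi_m(x))\leq D_1+\cdots+D_m\leq r_{m+1}/2.
\]
Define $x\mathrel{F_m}y$ if $\varphi_m(x)=\varphi_m(y)$. These are increasing Borel equivalence relations contained in $E$, and their classes are finite by the displayed inequality. So $F=\bigcup_mF_m$ is hyperfinite.

Let $x_0,\dots,x_{p+1}$ be $E$-equivalent. For all large $m$ we have $\rho_m(x_0,x_j)\leq r_m/2$ for every $j$, and hence $\varphi_{m-1}(x_j)\in B_m(x_0,r_m)$. Choose such an $m$ for which this ball meets at most $p+1$ members of $\sR_m$. Then $\varphi_m(x_i)=\varphi_m(x_j)$ for some $i\neq j$. Thus each $E$-class contains at most $p+1$ classes of $F$, and Fact~\ref{fact:index} applies.
\end{proof}

\section{Repeated Carving at a Single Scale}\label{sec:single}

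In this section we work at one scale $r$. Informally, the situation is as follows. We have a fixed partition into pieces. From time to time a piece is requested, and we respond by making a neighborhood of it into a new region, overwriting whatever was there. A nearby ball may be swallowed by the new region, split by it, or missed. With a random radius we could make splitting about $r$ times less likely than swallowing. A ball would then be split $p$ times in a row with frequency about $r^{-p}$. We need an estimate of this kind for every ball, and for requests that may depend on all our earlier choices. We obtain it by letting each piece play a game.

\subsection{A game for choosing radii}

Let $Y$ be a nonempty finite set and let $r\geq2$ be an integer. In each round of the game, player I names a function $f\colon Y\to\{1,2,\dots\}\cup\{\infty\}$, and player II answers with a number $k\in\{1,\dots,r^2\}$. An element $y\in Y$ is {\em hit} in this round if $f(y)=k$, and {\em covered} if $f(y)<k$. Let $h(y)$ and $c(y)$ be the numbers of rounds so far in which $y$ has been hit and covered, respectively.

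\begin{lem}\label{lem:game}
Player II has a strategy which guarantees that, for every $t$, after $t$ rounds every $y\in Y$ satisfies
\[
h(y)\leq\frac2r\,c(y)+2^{2-r}t+\log_2|Y|.
\]
\end{lem}

\begin{proof}
Give $y$ the weight $w(y)=2^{h(y)}(1-1/r)^{c(y)}$, and put $\delta=2^{1-r}$. Suppose player I names $f$. Let $W$ be the current total weight, and let $W_k$ and $W_{<k}$ be the weights of $\{y:f(y)=k\}$ and $\{y:f(y)<k\}$. Player II answers with the least $k\in\{1,\dots,r^2\}$ such that
\begin{equation}\label{eq:choice}
W_k\leq\frac1rW_{<k}+\delta W.
\end{equation}
If there were no such $k$, we would have $W_{<2}>\delta W$ and $W_{<k+1}\geq(1+1/r)W_{<k}$ for $2\leq k\leq r^2$. Since $(1+1/r)^r\geq2$, this would give
\[
W\geq W_{<r^2+1}>(1+1/r)^{r^2-1}\delta W\geq2^{r-1}\delta W=W,
\]
which is absurd.

After the round the total weight is $W+W_k-\frac1rW_{<k}$, and by \eqref{eq:choice} this is at most $(1+\delta)W$. So after $t$ rounds
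\[
2^{h(y)}(1-1/r)^{c(y)}\leq(1+\delta)^t|Y|.
\]
Take logarithms and use $-\log_2(1-1/r)\leq2/r$ and $\log_2(1+\delta)\leq2\delta$.
\end{proof}

The strategy is explicit and uses no ordering of $Y$. It can therefore be played on a Borel family of finite sets in a Borel way.

\subsection{Hits, covers and marks}\label{sub:marks}

Fix an integer $a\geq1$ and put
\begin{equation}\label{eq:constants}
b=10a^2,\qquad p=8a+10ab.
\end{equation}
Call an integer $r$ {\em admissible} if $r\geq10$ and
\begin{equation}\label{eq:admissible}
2^{2-r}r^{5ab}+3^ar^{4a^2}+\log_2(p+1)\leq r^{5a^2}.
\end{equation}
All sufficiently large integers are admissible.

For the rest of this section fix an admissible $r$ and a metric $\rho$ which satisfies (P1) and (P2) for all $s\geq r$. Let $\sP$ be a marker partition given by (P2) for $s=r^4$. We call its members {\em pieces}. For a piece $C$ and an integer $k\geq1$ put
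\[
C_k=B(C,4kr),\qquad C^*=B(C,r^4).
\]
We call $C^*$ the {\em range} of $C$. The following properties are immediate from (P1), (P2) and the triangle inequality.
\begin{enumerate}
\item[(G1)] Each point lies in the ranges of at most $r^{4a}$ pieces.
\item[(G2)] $C$ has diameter at most $r^{4a}$, the range $C^*$ has diameter at most $3r^{4a}$, and $\log_2|C^*|\leq3^ar^{4a^2}$.
\item[(G3)] If $k\leq r^2$ and $B(x,2r)$ meets $C_k$, then $x\in C^*$ and $B(x,2r)\subseteq C_{k+1}$.
\end{enumerate}
For $x\in C^*$ let $v_C(x)$ be the least $k\geq1$ such that $B(x,2r)$ meets $C_k$.

A {\em step} is a Borel family of pieces with pairwise disjoint ranges. We describe how to process a sequence of steps, each of which may depend on the outcome of the earlier ones. Every point $x$ has a {\em state} in $\{0,\dots,p\}$, which is initially $0$. Every piece $C$ keeps its own run of the game of Lemma~\ref{lem:game}, on the set
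\[
Y_C=C^*\times\{0,\dots,p\}.
\]
One round of this run is played for each step that contains $C$. In that round player I names the function
\[
f(x,j)=\begin{cases}v_C(x)&\text{if the current state of $x$ is $j$,}\\ \infty&\text{otherwise,}\end{cases}
\]
and player II answers with $k$ according to the strategy of Lemma~\ref{lem:game}. We then say that the set $C_k$ is {\em carved} at this step. The states of the points $x\in C^*$ are updated as follows.
\begin{itemize}
\item If $v_C(x)<k$, then $x$ is {\em covered}, and its state becomes $0$.
\item If $v_C(x)=k$, then $x$ is {\em hit}, and its state $j$ becomes $\min\{j+1,p\}$.
\end{itemize}
All other states are unchanged. We say that $x$ is {\em marked} at a step if it is hit while in state $p$.

By (G3) and the disjointness of the ranges, at most one set carved at a given step meets $B(x,2r)$. If one does, then $x$ is either hit or covered at that step. If $x$ is covered, then the carved set contains $B(x,2r)$.

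The next lemma is the key estimate.

\begin{lem}\label{lem:marks}
Consider a finite sequence of steps in which each piece occurs at most $r^{5ab}$ times. Then each point is marked fewer than $r^b$ times.
\end{lem}

\begin{proof}
Fix $x$. For $0\leq j\leq p$ let $h_j$ and $c_j$ be the numbers of steps at which $x$ is hit and covered, respectively, while in state $j$. For a piece $C$ with $x\in C^*$, let $h_{j,C}$ and $c_{j,C}$ be the contributions of $C$ to these numbers. They are exactly the numbers of hits and covers of the element $(x,j)$ in the game of $C$. By Lemma~\ref{lem:game}, (G2) and \eqref{eq:admissible},
\[
h_{j,C}\leq\frac2r\,c_{j,C}+r^{5a^2}.
\]
By (G1) there are at most $r^{4a}$ such pieces. Summing over them gives
\begin{equation}\label{eq:sum}
h_j\leq\frac2r\,c_j+r^{9a^2}.
\end{equation}

For $1\leq j\leq p$, the point $x$ can enter state $j$ only through a hit in state $j-1$, and each cover in state $j$ makes it leave that state. Hence $c_j\leq h_{j-1}$. Also $c_0\leq r^{4a}r^{5ab}$ by (G1) and the hypothesis. Applying \eqref{eq:sum} for $j=0,\dots,p$ in turn, we get
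\[
h_p\leq(2/r)^{p+1}r^{4a+5ab}+2r^{9a^2}.
\]
Since $2/r\leq r^{-1/2}$ and $p/2=4a+5ab$, the first term is at most $1$. Therefore $h_p\leq1+2r^{9a^2}<r^b$.
\end{proof}

\subsection{Safe points and injuries}

We continue with the same sequence of steps.

\begin{defn}\label{def:safe}
A point $y$ is {\em safe} at a given moment if some set carved so far contains $B(y,r)$, and at most $p$ of the sets carved after the last such set meet $B(y,r)$. The point $y$ is {\em injured} at a step if it is safe before the step and not safe after it.
\end{defn}

\begin{lem}\label{lem:safe}
\mbox{}
\begin{enumerate}
\item[(i)] Immediately after a step containing a piece $C$, every point of $C$ is safe.
\item[(ii)] If $y$ is injured at a step, then every $x\in B(y,r)$ is marked at that step.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $y\in C$, then $B(y,r)\subseteq C_k$ for every $k\geq1$.

(ii) Consider the steps that follow the last one at which a carved set contained $B(y,r)$, up to and including the present step. At exactly $p+1$ of them a carved set meets $B(y,r)$, and the present step is the last of these. Since $B(y,r)\subseteq B(x,2r)$, the point $x$ is hit or covered at each of these $p+1$ steps. It is not covered at any of the steps under consideration, since a set that covers $x$ contains $B(x,2r)$ and hence $B(y,r)$. So $x$ is in state $p$ just before the present step, and it is hit at the present step.
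\end{proof}

\section{A Finite Injury Construction of Marker Regions}\label{sec:injury}

In this section we prove Theorem~\ref{thm:main}. We run the process of Section~\ref{sec:single} at infinitely many scales. An injury at one scale causes a request at the next smaller scale. Lemma~\ref{lem:marks} will show that each piece is requested only finitely often, and this will force every point to end up safe at infinitely many scales.

\subsection{The construction}

Let $\rho_1\geq\rho_2\geq\cdots$ have polynomial markers of exponent $a$, and let $b$ and $p$ be as in \eqref{eq:constants}. Choose an integer $r_1$ such that every integer $r\geq r_1$ is admissible and $\rho_1$ satisfies (P1) and (P2) for all $s\geq r_1$. Define
\[
r_{m+1}=r_m^{5a}.
\]
By repeating each metric of the sequence finitely many times, we may assume that $\rho_m$ satisfies (P1) and (P2) for all $s\geq r_m$. This does not change $\bigcup_mE_{\rho_m}$.

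{\em Level $m$} is a copy of the setting of Section~\ref{sub:marks} with $r=r_m$ and $\rho=\rho_m$. Let $\sP_m$ be its partition into pieces. Each level has its own states, games and carved sets, and its own notions of safety and injury. By (G1) and (G2), the graph on $\sP_m$ that joins distinct pieces with intersecting ranges has bounded degree. By Fact~\ref{fact:color}, fix a Borel proper coloring of this graph with finitely many colors. Any Borel family of pieces of one color is then a step.

The construction proceeds in stages $n=1,2,\dots$. At stage $n$ we visit the levels $n,n-1,\dots,1$, in this order. At the start of the visit to level $m$ we declare some pieces of $\sP_m$ to be {\em active}.
\begin{enumerate}
\item[(R1)] If $m=n$, every piece of $\sP_m$ is active.
\item[(R2)] If $m<n$, a piece of $\sP_m$ is active if one of its points was injured at level $m+1$ during stage $n$.
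\end{enumerate}
The visit consists of one step for each color, taken in a fixed order. The step for a color consists of the active pieces of that color. Nothing is reset between stages. Thus the steps performed at level $m$ during stages $m,m+1,\dots$ form a single sequence, to which Section~\ref{sec:single} applies. Each stage has finitely many steps, and by induction all the data of the construction are Borel.

\subsection{Each level settles down}

\begin{lem}\label{lem:finite}
Each piece of $\sP_m$ is active at no more than $r_m^{5ab}$ stages.
\end{lem}

\begin{proof}
Fix $n$. We prove the bound for the first $n$ stages by downward induction on $m\leq n$. During these stages a piece of $\sP_n$ is active exactly once.

Let $m<n$, and assume the bound for level $m+1$. By Lemma~\ref{lem:marks}, during the first $n$ stages each point is marked fewer than $r_{m+1}^b$ times at level $m+1$. Let $C\in\sP_m$ and fix $x\in C$. Suppose that $C$ is active at a stage $n'>m$. Then some $y\in C$ is injured at level $m+1$ during stage $n'$. By (G2),
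\[
\rho_{m+1}(x,y)\leq\rho_m(x,y)\leq r_m^{4a}\leq r_{m+1}.
\]
By Lemma~\ref{lem:safe}(ii), $x$ is marked at level $m+1$ during stage $n'$. So $C$ is active at stage $m$ and at fewer than $r_{m+1}^b$ of the stages $m+1,\dots,n$. The total is at most $r_{m+1}^b=r_m^{5ab}$.
\end{proof}

By Lemma~\ref{lem:finite}, (G1) and (G3), only finitely many of the sets carved at level $m$ meet a given ball $B_m(x,r_m)$. In particular, whether $x$ is safe at level $m$ changes only finitely often. We say that $x$ is {\em finally safe} at level $m$ if it is safe there from some moment on.

\begin{lem}\label{lem:witness}
Every point is finally safe at infinitely many levels.
\end{lem}

\begin{proof}
Fix $x\in X$ and $m_0\geq1$. Choose $n_0\geq m_0$ such that $x$ is not injured at level $m_0$ during any stage $n\geq n_0$.

We claim the following for $n\geq n_0$ and $m_0\leq m\leq n$. Suppose that at stage $n$ the point $x$ is safe at level $m$, either at the start of the visit to that level or after one of its steps. Then at the end of stage $n$ it is safe at some level in $[m_0,m]$.

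We prove the claim by induction on $m$. If $x$ is safe at level $m$ at the end of the visit, we are done, because the rest of the stage does not affect level $m$. Otherwise $x$ is injured at level $m$ during stage $n$, and so $m>m_0$. By (R2), the piece of $\sP_{m-1}$ containing $x$ is active at stage $n$. By Lemma~\ref{lem:safe}(i), $x$ is safe at level $m-1$ after one of the steps of the visit to that level. The induction hypothesis completes the proof of the claim.

By (R1) and Lemma~\ref{lem:safe}(i), $x$ is safe at level $n_0$ after some step of stage $n_0$. By the claim, at the end of stage $n_0$ it is safe at some level in $[m_0,n_0]$. Applying the claim repeatedly, the same holds at the end of every later stage. Choose a stage after which the safety of $x$ no longer changes at any of the finitely many levels in $[m_0,n_0]$. It follows that $x$ is finally safe at some level $m\geq m_0$.
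\end{proof}

\subsection{The limiting marker regions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$. Every point belongs to a set carved at level $m$ during stage $m$, and it belongs to only finitely many sets carved at level $m$. So there is a last step at which it belongs to such a set. Let two points be in the same member of $\sR_m$ if they have the same last step and belong to the same set carved at that step. This defines a marker partition. Each member lies in the range of a piece, so by (G2) the $\rho_m$-mesh of $\sR_m$ is at most $D_m=3r_m^{4a}$.

We have $D_m\leq\frac3{10}r_{m+1}$ and $r_{m+1}\geq10r_m$. Hence $D_1+\cdots+D_{m-1}\leq r_m/2$.

Suppose that $x$ is finally safe at level $m$. Then there is a last set carved at level $m$ which contains $B_m(x,r_m)$, and at most $p$ later sets meet this ball. For every point of the ball, the last carved set containing it is one of these at most $p+1$ sets. So $B_m(x,r_m)$ meets at most $p+1$ members of $\sR_m$. By Lemma~\ref{lem:witness} this happens for infinitely many $m$, and Lemma~\ref{lem:criterion} shows that $\bigcup_mE_{\rho_m}$ is hyperfinite.
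\end{proof}

\begin{rem}
The polynomial bounds are what allow a single $p$ to serve at all levels. With weaker bounds the argument would need $p$ to grow with the level, and Lemma~\ref{lem:criterion} would no longer apply. We do not know how to remove this restriction.
\end{rem}

\section{Borel Graphs of Stretched Exponential Growth}\label{sec:growth}

In this section we deduce Theorem~\ref{thm:growth} and Corollary~\ref{cor:grig}. As in \cite{GMRS}, we first pass from pointwise growth bounds to uniform ones by changing the increasing sequence.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
For $j,n\geq1$ let $X_{j,n}$ be the Borel set of all $x$ such that $|B_{G_j}(x,r)|\leq2^{nr^\gamma}$ for all $r\geq1$. Define
\[
H_n=\bigcup_{j\leq n}G_j\res X_{j,n}.
\]
For each $j$ the sets $X_{j,n}$ increase to $X$. So the graphs $H_n$ increase, and $\bigcup_nH_n=\bigcup_nG_n$.

Let $r\geq1$, and suppose that $B=B_{H_n}(x,r)$ has more than one point. Let $j\leq n$ be largest such that some edge of $G_j\res X_{j,n}$ has both ends in $B$, and let $y$ be an end of such an edge. All edges of $H_n$ with both ends in $B$ belong to $G_j$. Hence $B\subseteq B_{G_j}(y,2r)$, and since $y\in X_{j,n}$,
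\[
|B_{H_n}(x,r)|\leq2^{2nr^\gamma}.
\]

Let $\rho_n$ be the path metric of $H_n$, and let $q$ be given by Corollary~\ref{cor:carve} for $\gamma$. For every $s\geq1$ there is a marker partition whose $\rho_n$-mesh and $s$-multiplicity are at most $(4ns)^q$. For large $s$ this is at most $s^{q+1}$, and also $2ns^\gamma\leq s^{q+1}$. So all the $\rho_n$ have polynomial markers of exponent $q+1$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grig}]
Write $\Gamma$ as an increasing union of finite symmetric sets $\Sigma_n$. Apply Theorem~\ref{thm:growth} to the Schreier graphs determined by the sets $\Sigma_n$.
\end{proof}

\section{Metabelian Groups and Linear Groups}\label{sec:groups}

In this section we prove Theorem~\ref{thm:groups}, in a more general form. Since (P2) allows polynomial multiplicity, we may cut a ball into polynomially many slices, one for each coset of a normal subgroup, and treat the slices separately. No information about stabilizers is needed.

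Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$, and write $|g|$ for word length.

\begin{defn}\label{def:tame}
A subgroup $N\leq\Gamma$ is {\em tame} if there are $c\geq1$ and $\gamma\in(0,1)$ with the following property. Let $d\geq2$ and $r\geq1$, and let $S\subseteq N$ be a symmetric set of at most $d$ elements, each of word length at most $d$. Then at most $2^{d^cr^\gamma}$ elements of $N$ are products of at most $r$ elements of $S$.
\end{defn}

\begin{thm}\label{thm:tame}
Let $\Gamma$ be a finitely generated group with a tame normal subgroup $N$ such that $\Gamma/N$ has polynomial growth. Then every Borel action of $\Gamma$ is hyperfinite.
\end{thm}

\begin{proof}
Let $\rho$ be the path metric of the Schreier graph of a Borel action of $\Gamma$ on $X$. We verify the hypothesis of Theorem~\ref{thm:dim}. Let $c$ and $\gamma$ witness that $N$ is tame, and let $q$ be given by Corollary~\ref{cor:carve} for $\gamma$. Write $\bar g$ for the image of $g$ in $\Gamma/N$. Fix $e$ such that, for $r\geq2$, the ball of radius $r$ in $\Gamma/N$ has at most $r^e$ elements.

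Let $s\geq2$, and let $T$ be the ball of radius $2s$ in $\Gamma/N$. For $t\in T$ choose a preimage $\tau(t)\in\Gamma$ with $|\tau(t)|\leq2s$, taking $\tau(1)=1$. Put
\[
S=\{\tau(\bar\sigma t)^{-1}\sigma\tau(t):\sigma\in\Sigma,\ t\in T,\ \bar\sigma t\in T\},
\qquad d=\max\{|\Sigma|(2s)^e,\,4s+1\}.
\]
Then $S$ is a symmetric subset of $N$ with at most $d$ elements, each of word length at most $d$.

Every $g\in N$ with $|g|\leq2s$ is a product of at most $2s$ elements of $S$. Indeed, write $g=\sigma_l\cdots\sigma_1$ with $l\leq2s$, and let $t_j=\bar\sigma_j\cdots\bar\sigma_1$. Then $t_0=t_l=1$, so
\[
g=\bigl(\tau(t_l)^{-1}\sigma_l\tau(t_{l-1})\bigr)\cdots\bigl(\tau(t_1)^{-1}\sigma_1\tau(t_0)\bigr).
\]

Let $\rho'$ be the path metric of the Schreier graph determined by $S$, so that $\rho\leq d\rho'$. If $|g|,|g'|\leq s$ and $\bar g=\bar g'$, then $g'g^{-1}$ is an element of $N$ of length at most $2s$. Hence $\rho'(g\cdot x,g'\cdot x)\leq2s$ for all $x$. It follows that each $\rho$-ball of radius $s$ is contained in the union of at most $s^e$ balls of $\rho'$ of radius $2s$.

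By tameness, a $\rho'$-ball of radius $r\geq1$ has at most $2^{d^cr^\gamma}$ points. Corollary~\ref{cor:carve} gives a marker partition whose mesh and $2s$-multiplicity with respect to $\rho'$ are at most $(4d^cs)^q$. With respect to $\rho$, this partition has mesh at most $d(4d^cs)^q$ and $s$-multiplicity at most $s^e(4d^cs)^q$. Both quantities are bounded by a polynomial in $s$, so Theorem~\ref{thm:dim} applies.
\end{proof}

\begin{lem}\label{lem:nilpotent}
Every nilpotent subgroup of a finitely generated group is tame.
\end{lem}

\begin{proof}
Let $N$ be nilpotent of class at most $l$, where $l\geq1$, and let $d$, $r$ and $S$ be as in Definition~\ref{def:tame}. Let $F$ be the free group on the set $S$. Consider the ring of integer polynomials in noncommuting variables $X_g$, $g\in S$, modulo the monomials of degree greater than $l$. By Magnus's theorem \cite[Chapter 5]{MKS}, the homomorphism from $F$ to the units of this ring given by $g\mapsto1+X_g$ has as its kernel the $(l+1)$st term of the lower central series of $F$. So two words with the same image have the same value in $N$.

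The image of a product of at most $r$ generators has all its coefficients in $[0,r^l]$, since each coefficient counts occurrences of a word of length at most $l$ as a subsequence. There are at most $(d+1)^l\leq d^{2l}$ monomials of degree at most $l$. Moreover,
\[
\log_2(r^l+1)\leq1+l\log_2r\leq(1+2l)r^{1/2}\leq d^{2l}r^{1/2}.
\]
So there are at most $2^{d^{4l}r^{1/2}}$ such products in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Finitely generated virtually nilpotent groups have polynomial growth \cite{Wolf}. The first assertion therefore follows from Theorem~\ref{thm:tame} and Lemma~\ref{lem:nilpotent}. For a metabelian group, take $N$ to be the commutator subgroup.

Let $\Gamma$ be a finitely generated amenable linear group over a field. It contains no nonabelian free group, so it is virtually solvable by the Tits alternative \cite{Tits}. By the Lie--Kolchin--Mal'cev theorem \cite[Theorem 3.6]{Weh}, it has a subgroup $\Gamma_0$ of finite index which is triangularizable over the algebraic closure of the field. Passing to the normal core, we may assume that $\Gamma_0$ is normal. Then $N=[\Gamma_0,\Gamma_0]$ is normal in $\Gamma$. It is conjugate to a group of unitriangular matrices, so it is nilpotent, and $\Gamma/N$ is virtually abelian.
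\end{proof}

Theorem~\ref{thm:tame} also applies to some groups of exponential growth that are not virtually solvable, such as the wreath product of the first Grigorchuk group with $\Z$.

\begin{cor}
Let $H$ be a finitely generated group of growth $\exp(O(r^\gamma))$, where $0<\gamma<1$, and let $Q$ be a finitely generated group of polynomial growth. Then every Borel action of $H\wr Q$ is hyperfinite.
\end{cor}

\begin{proof}
Use the standard generators of $H\wr Q$, and let $N=\bigoplus_QH$. Choose $A$ and $e$ such that the ball of radius $r\geq2$ has at most $2^{Ar^\gamma}$ elements in $H$ and at most $r^e$ elements in $Q$. An element of $N$ of word length at most $d$ is supported on the ball of radius $d$ in $Q$, and its entries have length at most $d$ in $H$. A product of at most $r$ such elements is supported on the same ball and has entries of length at most $dr$. There are at most $2^{Ad^e(dr)^\gamma}$ elements of this kind. So $N$ is tame, and Theorem~\ref{thm:tame} applies.
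\end{proof}

\end{document}
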